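\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Scattering and trapping for NLS with a well]{Scattering and trapping for NLS with a potential well}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing, mass-supercritical nonlinear Schr\"odinger equation on the line, with a short-range potential made of one negative well and arbitrary barriers. We prove that all $H^1$ solutions scatter if and only if the linear operator has no negative eigenvalue. The same criterion holds in dimension three for radial wells with regular zero energy, without symmetry of the data. For a compactly supported single well on the line which does have bound states, we determine the largest time-averaged density that it can retain: it is the square of the nonlinear ground state at zero frequency. The proofs rest on virial identities whose weights are built from positive stationary solutions.
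\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the large solutions of the defocusing equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u-Vu=|u|^\alpha u,\qquad u(0)=\varphi\in H^1(\R^d),
\end{equation}
where $d\in\{1,3\}$, $V\in L^1\cap L^\infty$ is real, $\alpha>0$, and $\alpha<4$ if $d=3$. The operator $A=-\Delta+V$ is self-adjoint, with essential spectrum $[0,\infty)$. The problem is globally well posed in $H^1$ \cite{Caz}, and each solution is bounded in $H^1$ by the conservation of
\[
M(u)=\int|u|^2,\qquad E(u)=\frac12\int\big(|\nabla u|^2+V|u|^2\big)+\frac1{\alpha+2}\int|u|^{\alpha+2}.
\]
A solution \emph{scatters} if there are $u_\pm\in H^1$ such that
\[
\|u(t)-e^{it\Delta}u_\pm\|_{H^1}\longrightarrow0\qquad\text{as }t\to\pm\infty.
\]

For $V=0$ and $\alpha>4/d$, all solutions scatter, by Ginibre and Velo \cite{GV} and Nakanishi \cite{Nak}. On the line, this was extended to a positive Dirac potential by Banica and Visciglia \cite{BV}, and to potentials with $V\ge0$ and $xV'\le0$ by Lafontaine \cite{Laf}; see \cite{DZ} for variable coefficients. In dimension three, Hong \cite{Hong} and Carles \cite{Car} allow the negative and non-repulsive parts of $V$ to be small, and Hong asks whether repulsivity is needed at all. Trapped trajectories have been treated when they are unstable \cite{Laf2}, or in the presence of damping \cite{LS}.

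There is one evident obstruction to scattering: a negative eigenvalue of $A$ produces standing waves \cite{RW}. The soliton resolution conjecture predicts that it is the only one. For general potentials, Tao \cite{Tao} obtains a compact attractor for radial solutions in dimension $d\ge11$, and Soffer and Stewart \cite{SS} split any solution on the line into a free wave and a weakly localized part. These results do not say when the non-radiating part vanishes, nor exactly how large it can be.

We answer both questions for potentials with one well. We write $L^1_1$ for $L^1(\R,(1+|x|)dx)$.

\begin{thm}\label{thm1}
Let $d=1$, $\alpha>4$ and $V\in L^1_1\cap L^\infty$. Suppose that there is an interval $I$ such that $V\le0$ on $I$ and $V\ge0$ outside $I$. Then every solution of \eqref{nls} scatters if and only if $A$ has no negative eigenvalue.
\end{thm}

Neither part of $V$ is assumed to be small, monotone or differentiable, so that stable trapping is allowed. The borderline case of a resonance at zero energy is included.

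\begin{thm}\label{thm2}
Let $d=3$ and $\frac43<\alpha<4$. Let $V$ be radial, with $|V(x)|\lesssim\langle x\rangle^{-\sigma}$ for some $\sigma>3$, and such that zero is neither an eigenvalue nor a resonance of $A$. Suppose that, for some $R_0\in[0,\infty)$ and $R_1\in[R_0,\infty]$, the profile of $V$ is non-negative and non-increasing on $(0,R_0)$, non-positive on $(R_0,R_1)$, and non-negative on $(R_1,\infty)$. Then every solution of \eqref{nls}, radial or not, scatters if and only if $A$ has no negative eigenvalue.
\end{thm}

The sign condition holds for every radial $V\le0$. It also allows a repulsive core and an arbitrary outer barrier.

Our last result concerns the other side of the threshold. It is a comparison principle for time averages, valid for data of any size and for any number of bound states.

\begin{thm}\label{thm3}
Let $d=1$ and $\alpha>\frac43$. Let $V$ be bounded and compactly supported, and such that $\{V<-\lambda\}$ is an interval for every $\lambda>0$. Suppose that $A$ has a negative eigenvalue. Then the equation
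\begin{equation}\label{Qeq}
-Q''+VQ+Q^{\alpha+1}=0
\end{equation}
has a positive solution, decaying like $|x|^{-2/\alpha}$, such that for every $x\in\R$
\begin{equation}\label{comp}
\sup_u\ \limsup_{T\to\infty}\frac1T\int_0^T|u(t,x)|^2\,dt=Q(x)^2,
\end{equation}
where the supremum is over all $H^1$ solutions of \eqref{nls}.
\end{thm}

The main point is the choice of the virial weight. If $h>0$ solves $h''=Vh$ on the line and $\psi=h^{-2}\int_0^xh^2$, then formally
\[
\frac d{dt}\im\int\psi\,\bar uu'=\int\psi'\Big(2h^2\big|(u/h)'\big|^2+\frac\alpha{\alpha+2}|u|^{\alpha+2}\Big).
\]
The potential no longer appears, and repulsivity is replaced by the condition $\psi'>0$. For a well without bound state, this condition holds if $h$ is taken, on each half-line, to be the Jost solution at zero energy. For Theorem \ref{thm3} we use $Q$ in place of $h$. The nonlinear terms are convex in $|u|^2$, and bounding them by their tangent at $Q^2$ shows that the time average of $|u|^2/Q^2-1$ is a subsolution of a coercive linear equation.

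The factorization behind this identity is the classical ground state representation. Conjugation by a ground state is used in the virial arguments of Kowalczyk, Martel and Mu\~noz \cite{KMM} near a soliton, and multipliers adapted to the potential appear in \cite{DS,Sof}. To pass from local decay to scattering, we combine Bourgain's induction on energy \cite{Bou,Nak} with the interaction Morawetz identity \cite{CKSTT,CGT,PV}. The division into a critical object and a rigidity argument is that of Kenig and Merle \cite{KM}, as in \cite{BV,Laf}.

\begin{rem}
We do not prove Theorem \ref{thm1} for general potentials with several wells. It does hold for any number of wells if $\int|xV|\le\frac1{10}$; see Remark \ref{small}. Nor does Theorem \ref{thm3} give convergence to a standing wave.
\end{rem}

\begin{rem}
If $\frac43<\alpha<4$, for instance for the cubic equation, then $Q\in L^2$. Theorem \ref{thm3} then says that the well retains on average a mass of at most $\int Q^2$, and that this constant is optimal. This is the analogue for \eqref{nls} of the sharp dynamical ionization bound conjectured by Lenzmann and Lewin \cite{LL} for the Hartree atom. The use of time-averaged virial identities to bound the trapped mass comes from \cite{Tao,LL}.
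\end{rem}

\subsection*{Notations}
We write $\|\cdot\|_a$ for the norm of $L^a(\R^d)$, $L^p(J)L^r$ for $L^p(J,L^r(\R^d))$, and $L^pL^r$ when $J=\R$. We set
\[
F(u)=|u|^\alpha u,\qquad \rho=|u|^2,\qquad j=\im(\bar u\nabla u),\qquad\tau_yu=u(\cdot-y).
\]
We fix $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Implicit constants may depend on $V$ and $\alpha$.

\section{Preliminaries}

Until the end of Section \ref{rig}, the hypotheses are those of Theorem \ref{thm1} or Theorem \ref{thm2}, and we assume that $A$ has no negative eigenvalue, that is, $A\ge0$. The exceptions are Sections \ref{stand} and \ref{ident}, which apply to \eqref{nls} in general. We use the exponents
\[
r=\alpha+2,\qquad\theta=\frac{d\alpha}{2r},\qquad q=\frac2\theta,\qquad p=\frac\alpha{1-\theta}.
\]
They satisfy $0<\theta<1$, $2<q<p$ and $p>\alpha+1$. Since $A\ge0$ and $V$ is bounded, the scalar product $(f,g)_A=((1+A)f,g)$ defines a norm equivalent to that of $H^1$. It is preserved by $e^{-itA}$.

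\subsection{Strichartz estimates}

The spectrum of $A$ is purely absolutely continuous under our hypotheses. Hence no projection is needed in the following statement.

\begin{prop}[Dispersive estimate; \cite{EKMT} for $d=1$, \cite{GS} for $d=3$]
For all $t\ne0$, $\|e^{-itA}f\|_\infty\lesssim|t|^{-d/2}\|f\|_1$.
\end{prop}

The result of \cite{EKMT} requires only $V\in L^1_1$, and covers the resonant case. By interpolation,
\begin{equation}\label{disp}
\|e^{-itA}f\|_r\lesssim|t|^{-\theta}\|f\|_{r'}.
\end{equation}
By density, $\|e^{-itA}f\|_r\to0$ as $|t|\to\infty$ for every $f\in H^1$.

Let $\mathcal DG=\int_0^te^{-i(t-s)A}G(s)ds$. The pair $(q,r)$ is admissible, so that \cite{KT}
\begin{equation}\label{s1}
\|e^{-itA}f\|_{L^qL^r}\lesssim\|f\|_2,\qquad\|\mathcal DG\|_{L^\infty L^2\cap L^qL^r}\lesssim\|G\|_{L^{q'}L^{r'}}.
\end{equation}
H\"older's inequality in time then gives
\begin{equation}\label{s2}
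\|e^{-itA}f\|_{L^pL^r}\lesssim\|f\|_2^{q/p}\|e^{-itA}f\|_{L^\infty L^r}^{1-q/p}\lesssim\|f\|_{H^1}.
\end{equation}
Finally, by \eqref{disp} and the Hardy--Littlewood--Sobolev inequality,
\begin{equation}\label{s3}
\|\mathcal DG\|_{L^pL^r}\lesssim\|G\|_{L^{p/(\alpha+1)}L^{r'}}.
\end{equation}

\subsection{Perturbative results}

\begin{prop}\label{stab}
For every $K\ge0$ there is $\epsilon>0$ with the following property. Let $J$ be $(0,\infty)$ or $(-\infty,0)$, and let $u,v$ be solutions of \eqref{nls} such that
\[
\|v\|_{L^p(J)L^r}\le K,\qquad\|e^{-itA}(u(0)-v(0))\|_{L^p(J)L^r}\le\epsilon.
\]
Then $\|u\|_{L^p(J)L^r}\le K+1$.
\end{prop}

\begin{proof}
Take $J=(0,\infty)$. The function $y(t)=\|u-v\|_{L^p(0,t)L^r}$ is finite and continuous. We have
\begin{equation}\label{lip}
\|F(u)-F(v)\|_{r'}\lesssim(\|v\|_r^\alpha+\|u-v\|_r^\alpha)\|u-v\|_r.
\end{equation}
Cut $J$ into $m=m(K)$ intervals $[t_k,t_{k+1})$ on which the norm of $v$ is small. For $t\in[t_k,t_{k+1})$, \eqref{s3} gives
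\[
y(t)\le\epsilon+CK^\alpha y(t_k)+\tfrac14y(t)+Cy(t)^{\alpha+1}.
\]
As long as $Cy^\alpha\le\frac14$, it follows that $y(t)\le2\epsilon+2CK^\alpha y(t_k)$, and hence that $y\le C(K)\epsilon$. For $\epsilon$ small, this holds on all of $J$ by continuity.
\end{proof}

\begin{prop}\label{scat}
A solution of \eqref{nls} which belongs to $L^pL^r$ scatters.
\end{prop}

\begin{proof}
To avoid differentiating $V$, we measure regularity by differences in time, in the spirit of \cite{Pec}. With $D_s=e^{-isA}-1$, the spectral theorem gives
\begin{equation}\label{besov}
\|f\|_{H^1}^2\simeq\|f\|_2^2+\int_0^1\|D_sf\|_2^2\,\frac{ds}{s^2}.
\end{equation}

Let $\delta(T)=\|u\|^\alpha_{L^p(T,\infty)L^r}$, and let $v$ be either $0$ or $u(\cdot+s)$ with $s\ge0$. Note that $\frac1{q'}=\frac\alpha p+\frac1q$. For $T$ large, \eqref{s1} and \eqref{lip} therefore give
\begin{equation}\label{diff}
\begin{split}
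\|F(v)-F(u)\|_{L^{q'}(T,\infty)L^{r'}}&\lesssim\delta(T)\|v-u\|_{L^q(T,\infty)L^r}\\
&\lesssim\delta(T)\|v(T)-u(T)\|_2.
\end{split}
\end{equation}
The choice $v=0$ shows that $f(T)=e^{iTA}u(T)$ has a limit $f_+$ in $L^2$. As $f(T)$ is bounded in $H^1$, we get $f_+\in H^1$ and $\|u(T)\|_r\to0$.

Now set $w_s=e^{iTA}(u(T+s)-u(T))$. By \eqref{diff} with $v=u(\cdot+s)$, and by \eqref{s1} on $(T,T+s)$,
\[
\|D_sf_+-w_s\|_2\lesssim\delta(T)\|w_s\|_2,\qquad\|w_s-D_sf(T)\|_2\lesssim s^{1/q'}\sup_{t\ge T}\|u(t)\|_r^{\alpha+1}.
\]
Thus, uniformly in $s\in(0,1)$ as $T\to\infty$,
\[
\|D_s(f_+-f(T))\|_2\le o(1)\big(\|D_sf(T)\|_2+s^{1/q'}\big).
\]
Since $1/q'>\frac12$, \eqref{besov} shows that $f(T)\to f_+$ in $H^1$.

Because $V\in L^1\cap L^\infty$, the wave operators for the pair $(A,-\Delta)$ exist and are complete \cite[Section XI.4]{RS}. Hence $e^{-it\Delta}e^{-itA}f_+$ has a limit $u_+$ in $L^2$, and $\|\nabla u_+\|_2^2=(Af_+,f_+)$ by intertwining. Since $\int V|e^{-itA}f_+|^2\to0$, the $H^1$ norms converge too, and the limit holds in $H^1$. Negative times are identical.
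\end{proof}

\subsection{Standing waves}\label{stand}

The following classical fact is the ``only if'' part of Theorems \ref{thm1} and \ref{thm2}.

\begin{prop}\label{sw}
Suppose that $-\omega_1=\inf\sigma(A)<0$, and let $0<\omega<\omega_1$. Then $E+\frac\omega2M$ has a negative minimum on $H^1$, attained at some $Q_\omega\ge0$. The function $e^{i\omega t}Q_\omega$ solves \eqref{nls} and does not scatter.
\end{prop}

\begin{proof}
The functional is coercive, because $\int|V||f|^2\le\|V\|_{r/\alpha}\|f\|_r^2$. It is weakly lower semicontinuous, because $f\mapsto\int V|f|^2$ is weakly continuous. It is negative on small multiples of the first eigenfunction, and does not increase when $f$ is replaced by $|f|$. This gives $Q_\omega$, and the Euler--Lagrange equation gives the solution. Its $L^r$ norm is a positive constant, whereas that of a free wave tends to zero.
\end{proof}

\section{Construction of a critical sequence}

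Consider the conserved quantity $N(u)=M(u)+2E(u)=\|u\|_A^2+\frac2r\|u\|_r^r$, and let
\[
N_c=\sup\Big\{N_0>0\ :\ \sup_{N(u)\le N_0}\|u\|_{L^pL^r}<\infty\Big\},
\]
where $u$ runs over the solutions of \eqref{nls}. By \eqref{s2} and Proposition \ref{stab} with $v=0$, we have $N_c>0$. We show that, if $N_c$ is finite, some solutions stay concentrated for arbitrarily long times.

\begin{lem}\label{cube}
If $\|f\|_{H^1}\le K$ and $\|f\|_r\ge\delta$, there is a unit cube $B$ such that $\|f\|_{L^r(B)}\ge\|f\|_{L^2(B)}\ge c(K,\delta)>0$.
\end{lem}

\begin{proof}
Summing Sobolev's inequality over a tiling by unit cubes gives $\|f\|_r^r\lesssim K^2\sup_B\|f\|_{L^r(B)}^{\alpha}$. On each cube, $\|f\|_{L^r(B)}\lesssim K^\theta\|f\|_{L^2(B)}^{1-\theta}$.
\end{proof}

\begin{prop}\label{crit}
If $N_c<\infty$, there are $\delta>0$, times $T_n\to\infty$ and solutions $u_n$, bounded in $L^\infty(\R,H^1)$, such that $\|u_n(t)\|_r\ge\delta$ for all $t\in[0,T_n]$.
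\end{prop}

\begin{proof}
Take solutions with $N(u_n)\le N_c+\frac1n$ and $\|u_n\|_{L^pL^r}>3n$. Choose $a_n<b_n$ so that the $L^pL^r$ norm of $u_n$ is at least $n$ on each of $(-\infty,a_n)$, $(a_n,b_n)$ and $(b_n,\infty)$. Since $\|u_n(t)\|_r$ is bounded, $b_n-a_n\to\infty$. After a translation in time, it is enough to bound $\|u_n(t)\|_r$ from below on $[a_n,b_n]$.

If this is impossible, then along a subsequence, and after another translation, we have $0\in[a_n,b_n]$ and $\varphi_n=u_n(0)\to0$ in $L^r$. In particular,
\begin{equation}\label{both}
\|u_n\|_{L^p(-\infty,0)L^r}\to\infty,\qquad\|u_n\|_{L^p(0,\infty)L^r}\to\infty.
\end{equation}
We pass to further subsequences freely.

\textbf{The linear flow concentrates.} By \eqref{both} and Proposition \ref{stab} with $v=0$, $\|e^{-itA}\varphi_n\|_{L^pL^r}$ is bounded from below. By \eqref{s2}, there are $t_n$ such that $f_n=e^{-it_nA}\varphi_n$ satisfies $\|f_n\|_r\ge c>0$. By Lemma \ref{cube}, $\tau_{-x_n}f_n\rightharpoonup f\ne0$ in $H^1$, where either $x_n=0$ or $|x_n|\to\infty$.

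For $\zeta\in C_c^\infty$, the product $(f_n,\tau_{x_n}\zeta)_A$ tends to $(f,\zeta)_A$ in the first case and to $(f,\zeta)_{H^1}$ in the second. We fix $\zeta$ so that this limit is not zero. Then $\gamma_n=e^{it_nA}\tau_{x_n}\zeta$ satisfies, by \eqref{disp},
\begin{equation}\label{gam}
|(\varphi_n,\gamma_n)_A|\gtrsim1,\qquad\|\gamma_n\|_A\simeq1,\qquad\|e^{-itA}\gamma_n\|_r\lesssim|t-t_n|^{-\theta},
\end{equation}
with constants independent of $n$.

\textbf{It does so at a distant time.} Fix $T>0$. We first note that $e^{it\Delta}\varphi_n\to0$ in $L^r$, uniformly for $|t|\le T$. Indeed, cut the frequencies smoothly at $\Lambda$. The low part is the convolution of $\varphi_n$ with a kernel bounded in $L^1$, and the high part is $O(\Lambda^{\theta-1})$ in $L^r$.

It follows that $Ve^{it\Delta}\varphi_n\to0$ in $L^2$. By Duhamel's formula, $e^{-itA}\varphi_n-e^{it\Delta}\varphi_n\to0$ in $L^2$, hence in $L^r$, uniformly for $|t|\le T$. Since $\|f_n\|_r\ge c$, we conclude that $|t_n|\to\infty$.

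\textbf{Removing the concentration.} Write $\varphi_n=\lambda_n\gamma_n+\tilde\varphi_n$ with $(\tilde\varphi_n,\gamma_n)_A=0$. By \eqref{gam}, $\lambda_n$ is bounded, $\|\tilde\varphi_n\|_A^2\le\|\varphi_n\|_A^2-2\eta$ for some $\eta>0$, and $\|\tilde\varphi_n\|_r\to0$. Hence $N(\tilde\varphi_n)\le N_c-\eta$ for large $n$, and the solutions $v_n$ with data $\tilde\varphi_n$ are bounded in $L^pL^r$.

Let $J=(0,\infty)$ if $t_n\to-\infty$, and $J=(-\infty,0)$ if $t_n\to+\infty$. Since $p\theta>1$, \eqref{gam} gives $\|e^{-itA}\gamma_n\|_{L^p(J)L^r}\to0$. By Proposition \ref{stab}, $u_n$ is bounded in $L^p(J)L^r$. This contradicts \eqref{both}.
\end{proof}

\section{The virial weight}

\subsection{Two identities}\label{ident}

For a real vector field $X\in W^{2,\infty}(\R^d)$ and $u\in H^1$, set
\[
\cV_X(u)=\int2\,\partial_lX_k\re(\partial_k\bar u\,\partial_lu)+\frac12\nabla\dv X\cdot\nabla\rho+V\dv(X\rho)+\frac\alpha r\dv X\,|u|^r.
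\]
Solutions of \eqref{nls} satisfy the standard identities
\begin{equation}\label{vir}
\partial_t\rho=-2\dv j,\qquad\frac d{dt}\int X\cdot j=\cV_X(u).
\end{equation}
For $H^2$ data, the second follows by pairing the equation with $2X\cdot\nabla u+(\dv X)u$. It extends to $H^1$ data by continuous dependence. No derivative of $V$ is involved.

\begin{lem}\label{fact}
On an interval, let $b\in W^{1,\infty}$ and $\psi\in W^{2,\infty}$ be real, and let $g=\psi'+2b\psi$. For $w\in H^1$ and $n=|w|^2$,
\begin{multline*}
2\psi'|w'|^2+\tfrac12\psi''n'+(b'+b^2)(\psi n)'\\
=2\psi'|w'-bw|^2+\tfrac12g'(n'-2bn)+\big((b^2\psi+b\psi')n\big)'.
\end{multline*}
\end{lem}

\begin{proof}
We have $|w'-bw|^2=|w'|^2-bn'+b^2n$ and $\frac12g'=\frac12\psi''+b'\psi+b\psi'$. On both sides, the coefficient of $n'$ is therefore $\frac12\psi''+(b'+b^2)\psi$, and the coefficient of $n$ is $(b'+b^2)\psi'$.
\end{proof}

\subsection{Choice of the weight}

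Let $\Omega=\R$ if $d=1$. If $d=3$, let $\Omega=(0,\infty)$, and regard $V$ as a function of $s=|x|$. When $d=1$ and $I$ is not empty, we translate so that $0\in I$. The next lemma is the only place where the shape of $V$ is used in Theorems \ref{thm1} and \ref{thm2}.

\begin{lem}\label{weight}
There is a bounded real function $b$ on $\Omega$, Lipschitz on each component of $\Omega\setminus\{0\}$, such that:
\begin{enumerate}
\item[(a)] $V=b'+b^2+U$ away from $0$, where $U=0$ if $d=1$, and $U$ is non-negative, non-increasing and compactly supported if $d=3$;
\item[(b)] $b\in L^1$, and $s\,b(s)\to0$ as $|s|\to\infty$;
\item[(c)] $b(0^+)\le b(0^-)$ if $d=1$;
\item[(d)] the solution of $\psi'+2b\psi=1$, $\psi(0)=0$, satisfies $\inf_\Omega\psi'>0$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Jost solutions.} Let $h_+$ be the solution of $h''=Vh$ defined by
\begin{equation}\label{jost}
h_+(s)=1+\int_s^\infty(y-s)V(y)h_+(y)\,dy.
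\end{equation}
It tends to $1$ at $+\infty$, and $|h_+'(s)|\lesssim\int_s^\infty|V|$ for $s\ge0$. If $d=1$, define $h_-$ in the same way from $-\infty$.

These functions are positive. Indeed, the form $\mathfrak q(f)=\int|f'|^2+V|f|^2$ is non-negative on $H^1_0(\Omega)$, because $A\ge0$; for $d=3$, apply this to $f(|x|)/|x|$. Suppose that $h_+(s_0)=0$ with $s_0\in\Omega$, and let $f_R=\mathbf 1_{s>s_0}h_+\chi(\cdot/R)$. Then
\[
\mathfrak q(f_R)=R^{-2}\int_{s_0}^\infty h_+^2\,\chi'(\cdot/R)^2\longrightarrow0.
\]
For a test function $\zeta$ and $R$ large, $\mathfrak q(f_R,\zeta)=-h_+'(s_0)\zeta(s_0)$. The Cauchy--Schwarz inequality for $\mathfrak q$ gives $h_+'(s_0)=0$, which is absurd. The same holds for $h_-$. If $d=3$, we also have $h_+(0)\ne0$, since otherwise $h_+(|x|)/|x|$ would be a resonance at zero.

Set $\beta=h_+'/h_+$ on $[0,\infty)$. It satisfies (b) there, and $\beta'=V-\beta^2$. We record two facts. On an interval where $V\le0$, $\beta$ is non-increasing. On a half-line $(s_1,\infty)$ where $V\ge0$, $h_+$ is convex and bounded, so that $\beta\le0$.

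\textbf{The case $d=1$.} Take $b=h_\pm'/h_\pm$ for $\pm s>0$. Then (a) and (b) hold. We have $(h_-/h_+)'=W/h_+^2$, where $W=h_-'h_+-h_-h_+'$ is constant. Since $h_-/h_+$ stays positive as $s\to+\infty$, we get $W\ge0$, which is (c). By the two facts above,
\begin{equation}\label{mono}
\max(b,0)\text{ is non-increasing on }(0,\infty),
\end{equation}
and the same is true for $s\mapsto-b(-s)$.

\textbf{The case $d=3$.} By the two facts, $\max(\beta,0)$ is non-increasing on $[R_0,\infty)$. If $\beta(R_0)\le0$, then $\beta\le0$ on $(0,R_0)$, where $h_+$ is convex. We take $b=\beta$ and $U=0$.

If $\beta(R_0)>0$, let $s_*$ be the smallest $s\in[0,R_0]$ such that $V\le\beta^2$ on $(s,R_0)$. Then $\beta$ is non-increasing on $(s_*,R_0)$. If $s_*>0$, there are points of $(0,s_*]$ arbitrarily close to $s_*$ where $V>\beta^2$. As $V$ is non-increasing on $(0,R_0)$, it follows that $V\ge\beta(s_*)^2$ on $(0,s_*)$. We take
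\[
b(s)=\beta(\max(s,s_*)),\qquad U=\big(V-\beta(s_*)^2\big)\mathbf 1_{s<s_*}.
\]
In both cases, (a), (b) and \eqref{mono} hold.

\textbf{Proof of (d).} For $s>0$,
\[
\psi(s)=\int_0^s\exp\Big(-2\int_y^sb\Big)dy>0.
\]
If $b(s)\le0$, then $\psi'(s)\ge1$. If $b(s)>0$, then $b\ge b(s)$ on $(0,s)$ by \eqref{mono}. Hence $2b(s)\psi(s)\le1-e^{-2sb(s)}$, and $\psi'(s)>0$. Negative $s$ are treated by symmetry. Finally, $\psi'$ is continuous, equals $1$ at the origin, and tends to $1$ at infinity by (b).
\end{proof}

\begin{rem}\label{small}
Let $d=1$, $A\ge0$ and $\int|xV|\le\frac1{10}$, with no condition on the sign of $V$. Then (a), (b) and (c) hold as before. For $s\ge0$, \eqref{jost} gives $|h_+-1|\le\frac19$ and $|sh_+'|\le\frac19$, and likewise for $h_-$. Thus $|2b\psi|\le\frac14(\frac{10}8)^2<1$, and (d) holds. The conclusion of Theorem \ref{thm1} is therefore valid for these potentials too.
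\end{rem}

\section{Rigidity}\label{rig}

We now exclude the sequence of Proposition \ref{crit}. The weight of the previous section shows that solutions leave the region of the potential. An interaction estimate then shows that they cannot stay concentrated elsewhere.

\begin{prop}\label{local}
Let $u$ be a solution of \eqref{nls} with $\|u\|_{L^\infty H^1}\le K$. For $R\ge1$ and $T>0$,
\[
\frac1T\int_0^T\int_{|x|\le R}|u|^r\le C(K)\Big(\frac RT+\epsilon(R)\Big),
\]
where $\epsilon(R)=R^{-1}+\sup_{|s|\ge R}|s\,b(s)|$ tends to zero as $R\to\infty$.
\end{prop}

\begin{proof}
Let now $\psi$ solve
\[
\psi'+2b\psi=g:=\chi(\cdot/R),\qquad\psi(0)=0.
\]
It has the sign of $s$, and $|\psi|\lesssim\min(|s|,R)$ because $b\in L^1$. The product $b\psi$ is Lipschitz across the origin, so that $\psi\in W^{2,\infty}(\Omega)$. By Lemma \ref{weight}(d) and the equation,
\begin{equation}\label{psi}
\psi'\ge c>0\quad\text{for }|s|\le R,\qquad\psi'\ge-C\epsilon(R)\quad\text{for }|s|\ge R,
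\end{equation}
with $c$ and $C$ independent of $R$. Take $X=\psi$ if $d=1$, and $X=\psi(|x|)x/|x|$ if $d=3$. In the second case $X\in W^{2,\infty}$, because $(\psi/s)'$ and $s(\psi/s)''$ are bounded. We claim that, for $\|u\|_{H^1}\le K$,
\begin{equation}\label{lower}
\cV_X(u)\ge\frac{c\alpha}r\int_{|x|\le R}|u|^r-C(K)\epsilon(R).
\end{equation}
Since $|\int X\cdot j|\lesssim RK^2$, the proposition follows from this by integrating \eqref{vir} in time.

If $d=1$, we apply Lemma \ref{fact} on each half-line. As $\psi(0)=0$ and $\psi'(0)=1$,
\[
\cV_X(u)=\int\psi'\Big(2|u'-bu|^2+\frac\alpha r|u|^r\Big)+\frac12\int g'(\rho'-2b\rho)+\big(b(0^-)-b(0^+)\big)\rho(0).
\]
The second term is $O(K^2/R)$, and the third is non-negative. Hence \eqref{psi} gives \eqref{lower}.

If $d=3$, we may assume by density that $u\in C_c^\infty$. For $\nu\in\mathbb S^2$, let $w(s)=s\,u(s\nu)$ and $n=|w|^2=s^2\rho$. Primes denote derivatives in $s$. From $|w'|^2=s^2|u'|^2+(s\rho)'$, we get
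\[
s^2\Big(2\psi'|u'|^2+\frac12\Big(\psi'+\frac{2\psi}s\Big)'\rho'\Big)=2\psi'|w'|^2+\frac12\psi''n'-\big((\psi+s\psi')\rho\big)',
\]
and the last term has integral zero. Also, $s^2\dv(X\rho)=(\psi n)'$. The contributions to $\cV_X$ of the angular derivatives and of $\frac{2\psi}s|u|^r$ are non-negative. Thus Lemmas \ref{fact} and \ref{weight}(a) give
\begin{multline*}
\cV_X(u)\ge\frac\alpha r\int\psi'|u|^r\,dx\\
+\int_{\mathbb S^2}\int_0^\infty\Big(2\psi'|w'-bw|^2+\frac12g'(n'-2bn)+U(\psi n)'\Big)ds\,d\nu.
\end{multline*}
The function $U$ is a positive superposition of indicators of intervals $(0,s_1)$, and $\int_0^{s_1}(\psi n)'=(\psi n)(s_1)\ge0$. Its contribution is therefore non-negative. Since $\iint(|w'|^2+|w|^2)\,ds\,d\nu\le\|u\|_{H^1}^2$, \eqref{lower} follows again from \eqref{psi}.
\end{proof}

\begin{prop}\label{inter}
Let $u$ be a solution of \eqref{nls} with $\|u\|_{L^\infty H^1}\le K$. Then
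\[
\frac1T\int_0^T\iint_{|x-y|\le2}|u(x)|^r|u(y)|^2\le C(K)\Big[\frac1T+\Big(\frac1T\int_0^T\int|V||u|^2\Big)^{1/2}\Big].
\]
\end{prop}

\begin{proof}
Let $a(x)=\langle x\rangle$ and $X(t)=\nabla a*\rho(t)$, which is bounded in $W^{2,\infty}$. By \eqref{vir},
\begin{align*}
\frac d{dt}\int X\cdot j={}&2\iint\partial_{kl}a(x-y)\big[\rho(y)\re(\partial_k\bar u\,\partial_lu)(x)-j_k(x)j_l(y)\big]\\
&+\frac12\iint\Delta a(x-y)\nabla\rho(x)\cdot\nabla\rho(y)\\
&+\frac\alpha r\iint\Delta a(x-y)|u(x)|^r\rho(y)+\int V\dv(X\rho).
\end{align*}
The first term is non-negative: symmetrize in $(x,y)$, and apply the Cauchy--Schwarz inequality for the positive matrix $\nabla^2a(x-y)$. The second is non-negative because
\[
\Delta a=(d-1)\langle x\rangle^{-1}+\langle x\rangle^{-3}
\]
is a positive superposition of Gaussians, hence a positive definite kernel. The third controls the integrand in the statement. The fourth is at most $C(K)(\int|V||u|^2)^{1/2}$ in absolute value. It remains to integrate in time, using $|\int X\cdot j|\le K^4$.
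\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
If $A$ has a negative eigenvalue, Proposition \ref{sw} gives a solution which does not scatter.

Suppose that $A\ge0$ and $N_c<\infty$, and let $u_n$, $T_n$ be given by Proposition \ref{crit}. By H\"older's inequality,
\[
\int|V||u|^2\le\|V\|_{r/\alpha}\|u\|_{L^r(|x|\le R)}^2+\|V\|_{L^{r/\alpha}(|x|>R)}\|u\|_r^2.
\]
Proposition \ref{local} with $R=\sqrt{T_n}$ thus shows that $T_n^{-1}\int_0^{T_n}\int|V||u_n|^2\to0$. By Proposition \ref{inter},
\[
\frac1{T_n}\int_0^{T_n}\iint_{|x-y|\le2}|u_n(x)|^r|u_n(y)|^2\longrightarrow0.
\]
But Lemma \ref{cube} bounds the double integral from below by a positive constant, for all $t\in[0,T_n]$. This contradiction shows that $N_c=\infty$. Every solution is then in $L^pL^r$, and scatters by Proposition \ref{scat}.
\end{proof}

\section{Wells with bound states}

In this section the hypotheses are those of Theorem \ref{thm3}, and $r=\alpha+2$ as before. We take $L$ such that $V$ is supported in $(-L,L)$.

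\begin{lem}\label{Qlem}
Along a sequence $\omega\to0$, the functions $Q_\omega$ of Proposition \ref{sw} converge locally uniformly to a positive solution $Q$ of \eqref{Qeq}. There are $c_\alpha>0$, $x_+<L$ and $x_->-L$ such that
\begin{equation}\label{tail}
Q(x)=c_\alpha|x-x_\pm|^{-2/\alpha}\qquad\text{for }\pm x\ge L.
\end{equation}
For some $x_0$, $Q$ is non-decreasing on $(-\infty,x_0]$ and non-increasing on $[x_0,\infty)$.
\end{lem}

\begin{proof}
We have $Q_\omega''=(V+\omega+Q_\omega^\alpha)Q_\omega$. The bounded open set $\{Q_\omega^\alpha>\|V\|_\infty\}$ is empty, since $Q_\omega$ is convex on it. Hence $Q_\omega$ is bounded in $W^{2,\infty}$, and a subsequence converges in $C^1_{loc}$ to a bounded solution $Q\ge0$ of \eqref{Qeq}. For $\omega\le\omega_1/2$, the minimum of $E+\frac\omega2M$ is less than a fixed negative number. Thus $\int|V|Q_\omega^2$ is bounded from below, and $Q\ne0$. By uniqueness for the differential equation, $Q>0$.

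For $|x|\ge L$, we have $Q''=Q^{\alpha+1}$. As $Q$ is bounded, $Q$ and $Q'$ tend to zero at infinity. Therefore $(Q')^2=\frac2rQ^r$ there, which gives \eqref{tail}.

If the last claim were false, there would be $x_1<y<x_2$ and $m$ such that
\[
Q(y)<m<\min(Q(x_1),Q(x_2)).
\]
Let $J_1,J_2$ be the components of $\{Q>m\}$ containing $x_1,x_2$, and let $J_0$ be the component of $\{Q<m\}$ containing $y$. These intervals are bounded, and $J_0$ lies between the other two. Now $Q''=(V+Q^\alpha)Q$. Since $Q$ is not convex on $J_1$ or on $J_2$, each of them contains points where $V<-Q^\alpha<-m^\alpha$. Since $Q$ is not concave on $J_0$, it contains points where $V>-Q^\alpha>-m^\alpha$. Then $\{V<-m^\alpha\}$ is not an interval, contrary to the hypothesis.
\end{proof}

From now on, let
\[
b=Q'/Q,\qquad\cL g=-Q^{-2}(Q^2g')'+\alpha Q^\alpha g=-g''-2bg'+\alpha Q^\alpha g.
\]
Then $b\in W^{1,\infty}$ and $V=b'+b^2-Q^\alpha$. Differentiating this relation shows that $\cL b=0$ for $|x|\ge L$.

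\begin{prop}\label{tangent}
Let $\psi\in W^{2,\infty}(\R)$ be non-decreasing, and constant near $+\infty$ and near $-\infty$. Suppose that $g=\psi'+2b\psi$ is $C^2$. Then $\cL g$ has compact support, and for every $u\in H^1$,
\[
\cV_\psi(u)\ge\frac12\int(\cL g)\,(|u|^2-Q^2).
\]
\end{prop}

\begin{proof}
Near $\pm\infty$, $g$ is a multiple of $b$. This gives the first claim, and shows that there are no boundary terms below. By Lemma \ref{fact},
\[
\cV_\psi(u)=\int\psi'\Big(2|u'-bu|^2+\frac\alpha r\rho^{r/2}\Big)+\frac12\int g'(\rho'-2b\rho)-\int Q^\alpha(\psi\rho)'.
\]
The last term equals $\int\alpha b\psi Q^\alpha\rho=\frac\alpha2\int(g-\psi')Q^\alpha\rho$. After an integration by parts in the second term, we get
\[
\cV_\psi(u)\ge\frac12\int(\cL g)\rho+\int\psi'\Big(\frac\alpha r\rho^{r/2}-\frac\alpha2Q^\alpha\rho\Big).
\]
The last bracket is a convex function of $\rho\ge0$. Its minimum is attained at $\rho=Q^2$, and equals $-\frac{\alpha^2}{2r}Q^r$. On the other hand,
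\[
\frac12\int(\cL g)Q^2=\frac\alpha2\int(\psi'+2b\psi)Q^r=\frac\alpha2\Big(1-\frac2r\Big)\int\psi'Q^r=\frac{\alpha^2}{2r}\int\psi'Q^r.
\]
Since $\psi'\ge0$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By Lemma \ref{Qlem}, the solutions $e^{i\omega t}Q_\omega$ show that the supremum in \eqref{comp} is at least $Q(x)^2$. For the converse, fix a solution $u$ and a function $\phi\in C_c^\infty$ with $\phi\ge0$. Enlarge $L$ so that $\phi$ is supported in $(-L,L)$.

We first solve $\cL g=\phi$ with $g\ge0$. To this end, minimize over real $g\in H^1(-L,L)$ the strictly convex functional
\[
\int_{-L}^LQ^2\big((g')^2+\alpha Q^\alpha g^2-2\phi g\big)+\sum_\pm\frac{(Q^2g^2)(\pm L)}{|\pm L-x_\pm|}.
\]
It does not increase when $g$ is replaced by $|g|$, so that the minimizer is non-negative. It solves $\cL g=\phi$, with $g'=-g/(x-x_\pm)$ at $x=\pm L$. By \eqref{tail}, $b=-\frac2\alpha(x-x_\pm)^{-1}$ for $\pm x\ge L$. We may therefore extend $g$ by a multiple of $b$ on each side, and obtain a non-negative $C^2$ solution on $\R$.

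Now let
\[
\psi(x)=Q(x)^{-2}\int_{x_0}^xQ^2g,\qquad\text{so that}\quad\psi'+2b\psi=g.
\]
By Lemma \ref{Qlem}, $b\psi\le0$, and hence $\psi'\ge0$. For $\pm x\ge L$, $\psi$ is a linear combination of $1$ and $|x-x_\pm|^{4/\alpha}$. For $R$ large, we truncate it by setting
\[
\psi_R(x)=\int_{x_0}^x\chi(y/R)\psi'(y)\,dy,\qquad g_R=\psi_R'+2b\psi_R.
\]
Proposition \ref{tangent} applies to $\psi_R$. We have $\cL g_R=\phi$ for $|x|\le R$, and $\cL g_R=0$ for $|x|\ge2R$. For $R\le|x|\le2R$,
\[
|\psi_R^{(k)}|\le C_kR^{4/\alpha-k},\qquad|b^{(k)}|\le C_kR^{-1-k},\qquad Q^\alpha\le CR^{-2},
\]
so that $|\cL g_R|\le CR^{4/\alpha-3}$ there. Consequently,
\[
\cV_{\psi_R}(u(t))\ge\frac12\int\phi\,(|u(t)|^2-Q^2)-CR^{4/\alpha-3}M(u)-CR^{-2}.
\]
For fixed $R$, $\int\psi_R\,j$ is bounded in time. By \eqref{vir}, the mean of the left-hand side over $[0,T]$ tends to zero as $T\to\infty$. We then let $R\to\infty$ and use $\alpha>\frac43$, which gives
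\[
\limsup_{T\to\infty}\frac1T\int_0^T\int\phi\,|u|^2\le\int\phi\,Q^2.
\]
Finally, $u$ is bounded in $H^1(\R)$, so that $|u(t)|^2$ is H\"older continuous in $x$ uniformly in $t$. Letting $\phi$ tend to the Dirac mass at $x$ completes the proof of \eqref{comp}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BV} V. Banica and N. Visciglia, \emph{Scattering for NLS with a delta potential}, J. Differential Equations 260 (2016).

\bibitem{Bou} J. Bourgain, \emph{Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case}, J. Amer. Math. Soc. 12 (1999).

\bibitem{Car} R. Carles, \emph{On semi-classical limit of nonlinear quantum scattering}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, AMS, 2003.

\bibitem{CGT} J. Colliander, M. Grillakis and N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 62 (2009).

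\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004).

\bibitem{DZ} P. D'Ancona and A. Zanni, \emph{Scattering for the defocusing NLS on the line with variable coefficients}, arXiv:2303.16269.

\bibitem{DS} K. Datchev and J. Shapiro, \emph{Semiclassical estimates for scattering on the real line}, Comm. Math. Phys. 376 (2020).

\bibitem{EKMT} I. Egorova, E. Kopylova, V. A. Marchenko and G. Teschl, \emph{Dispersion estimates for one-dimensional Schr\"odinger and Klein--Gordon equations revisited}, Russian Math. Surveys 71 (2016).

\bibitem{GV} J. Ginibre and G. Velo, \emph{Scattering theory in the energy space for a class of nonlinear Schr\"odinger equations}, J. Math. Pures Appl. 64 (1985).

\bibitem{GS} M. Goldberg and W. Schlag, \emph{Dispersive estimates for Schr\"odinger operators in dimensions one and three}, Comm. Math. Phys. 251 (2004).

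\bibitem{Hong} Y. Hong, \emph{Scattering for a nonlinear Schr\"odinger equation with a potential}, Commun. Pure Appl. Anal. 15 (2016).

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

\bibitem{KM} C. E. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006).

\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes}, J. Eur. Math. Soc. 24 (2022).

\bibitem{Laf} D. Lafontaine, \emph{Scattering for NLS with a potential on the line}, Asymptot. Anal. 100 (2016).

\bibitem{Laf2} D. Lafontaine, \emph{Scattering for NLS with a sum of two repulsive potentials}, arXiv:1812.04968.

\bibitem{LS} D. Lafontaine and B. Shakarov, \emph{Scattering for defocusing cubic NLS under locally damped strong trapping}, arXiv:2502.06306.

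\bibitem{LL} E. Lenzmann and M. Lewin, \emph{Dynamical ionization bounds for atoms}, Anal. PDE 6 (2013).

\bibitem{Nak} K. Nakanishi, \emph{Energy scattering for nonlinear Klein--Gordon and Schr\"odinger equations in spatial dimensions 1 and 2}, J. Funct. Anal. 169 (1999).

\bibitem{Pec} H. Pecher, \emph{Solutions of semilinear Schr\"odinger equations in $H^s$}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 67 (1997).

\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics III: Scattering theory}, Academic Press, 1979.

\bibitem{RW} H. A. Rose and M. I. Weinstein, \emph{On the bound states of the nonlinear Schr\"odinger equation with a linear potential}, Phys. D 30 (1988).

\bibitem{Sof} A. Soffer, \emph{Remark on the notion of adapted conformal and other estimates}, arXiv:2012.14362.

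\bibitem{SS} A. Soffer and G. Stewart, \emph{Scattering and localized states for defocusing nonlinear Schr\"odinger equations with potential}, arXiv:2402.11366.

\bibitem{Tao} T. Tao, \emph{A global compact attractor for high-dimensional defocusing non-linear Schr\"odinger equations with potential}, Dyn. Partial Differ. Equ. 5 (2008).

\end{thebibliography}

\end{document}
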